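\documentclass{IEEEtran}
\usepackage{cite}
\usepackage{amsmath,amssymb,amsfonts,amsthm}

\theoremstyle{remark}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{assumption}{Assumption}
\newtheorem{corollary}{Corollary}

\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\QEDB}{\hfill\ensuremath{\blacksquare}}
\allowdisplaybreaks

\begin{document}

\title{\huge The Round Complexity of Curvature Aided Decentralized Optimization: Interior-Point Methods Are Nearly Optimal}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper determines, up to a subpolynomial factor, how many communication rounds can be saved by exchanging curvature or any other information. Agents on a fixed network minimize a sum of private convex functions on $\R^d$ with condition number $\kappa$ to high accuracy $\varepsilon$. Local computation is unrestricted, and a message may contain $\exp(d^{o(1)})$ arbitrary bits. We prove that every randomized algorithm needs $\Omega(\min\{\sqrt{\kappa},d^{1/2-o(1)}\}\log(1/\varepsilon))$ rounds. The first term is attained by accelerated gradient descent. The second is attained, up to the factor $d^{o(1)}$, by an interior-point method that exchanges Hessians. Thus, in the worst case, curvature starts to save rounds at $\kappa\approx d$, and nothing richer than a Hessian gives a further polynomial saving. We also show that linear programs with $d$ variables and polynomially many constraints require nearly $\sqrt d$ rounds with polynomial messages, and nearly $\sqrt d$ streaming passes with polynomial memory. This matches the exponent of the Lee--Sidford method. Both results rest on a nested code that embeds $k$ steps of pointer chasing in a convex problem of dimension $k^{2+o(1)}$.
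\end{abstract}

\section{Introduction}
\IEEEPARstart{W}{hen} the data of an optimization problem are spread over a network, the running time is often governed by how many times the agents must wait for one another. We study this number for the problem
\begin{equation}
\underset{x\in\R^d}{\text{minimize}}\quad \sum_{i=1}^m f_i(x),\label{prob}
\end{equation}
where the convex function $f_i$ is known only to agent $i$, and messages travel along the edges of a graph.

First-order methods send one vector per round. For functions with condition number $\kappa$, accelerated variants reach accuracy $\varepsilon$ in $\mathcal{O}(\sqrt\kappa\log(1/\varepsilon))$ rounds on a fixed graph \cite{Nesterov,Scaman}. This is slow for ill-conditioned problems.

Curvature is the standard remedy. Li, Voulgaris, Stipanovi\'c, and Freris \cite{DRUID} incorporate local Newton and BFGS steps in a primal-dual method without enlarging its messages. Other designs spend additional communication on a better approximation of the global Newton step \cite{ESOM,DiSCO,Hu,Agafonov}. If agents may transmit Hessians, interior-point methods \cite{NN} need about $\sqrt{d}\log(\kappa/\varepsilon)$ rounds on a fixed graph. For linear programs, the method of Lee and Sidford \cite{LS} takes about $\sqrt d$ iterations, with only polylogarithmic dependence on the number of constraints, and it has distributed and streaming implementations \cite{Ghadiri,Liu}. Yet an agent knows its entire function. It could send higher derivatives, a large sample of its data, or any other summary. The question is whether such messages lead to fewer rounds.

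Existing lower bounds do not answer it. Arjevani and Shamir \cite{AS} prove the bound $\Omega(\sqrt\kappa\log(1/\varepsilon))$ in high dimension for algorithms whose iterates stay in prescribed linear spans. They remove this restriction for one round and leave the multi-round case open. Bounds for networks use similar restrictions \cite{Scaman,Yarmoshik,Kluger}. Unrestricted bounds on the total number of bits \cite{TL,AK,VWW,Ghadiri} concern amounts that fit in one message of polynomial size. Assadi, Karpov, and Zhang \cite{AKZ} prove a trade-off between rounds and bits for planar linear programs, where the number of rounds is at most logarithmic in the number of constraints. Finally, minimizing an \emph{unknown} function by batches of oracle queries requires about $\sqrt d$ batches \cite{Bubeck}, which improves the bound $d^{1/3}$ originating in \cite{Nemirovski}. Those hard functions have short descriptions, so an agent that held one could simply transmit it.

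\noindent\textbf{Contributions}:
\begin{itemize}
\item We prove a lower bound of order $\min\{\sqrt\kappa,d^{1/2-o(1)}\}\log(1/\varepsilon)$ for arbitrary randomized algorithms with messages of $\exp(d^{o(1)})$ bits. On a network, the bound is multiplied by the distance between the agents holding the data (Theorem~\ref{main}).
\item We deduce that on a fixed network the better of accelerated gradient descent and path following is optimal up to a factor $d^{o(1)}$, jointly in $d$, $\kappa$, and $\varepsilon$ (Corollary~\ref{tight}).
\item We prove that the exponent $1/2$ is also optimal for linear programs with polynomially many constraints, in the distributed and streaming models (Theorem~\ref{lp}).
\end{itemize}

\noindent\textbf{Notation}: The Euclidean norm and inner product are $\norm{\cdot}$ and $\ip{\cdot}{\cdot}$, and $\log$ is to base $2$. A function is $L$-smooth if its gradient is $L$-Lipschitz. The indicator vector of a set $U$ is $\one_U$, and $\one_{\ge t}$ is the sequence that equals $1$ at indices at least $t$ and $0$ elsewhere. When two paths $p,p'$ are compared, primed symbols refer to $p'$.

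\section{Preliminaries}
This section fixes the model and recalls two known tools. Their short proofs are included for completeness.

\subsection{Problem formulation}
The agents are the $m\ge2$ vertices of a connected undirected graph $G$. Throughout, $d,\kappa\ge2$.

\begin{assumption}\label{asf}
Each $f_i$ is $1$-strongly convex and $\kappa$-smooth, and $\norm{\nabla f_i(0)}\le1$.
\end{assumption}
The last condition fixes the scale. It implies that the solution $x^\star$ of (\ref{prob}) satisfies $\norm{x^\star}\le1$.

\begin{assumption}\label{asa}
In each round, every agent sends a string of $B$ bits to each neighbor. The string is an arbitrary function of the agent's objective, the messages it received in earlier rounds, and shared randomness. At the end, one designated agent outputs a point $\hat x$.
\end{assumption}
We write $R^\star$ for the least number of rounds in which such an algorithm achieves $\norm{\hat x-x^\star}\le\varepsilon$ with probability at least $2/3$ on every instance satisfying Assumption~\ref{asf}. The model covers exact local minimization, compression, and random activation of agents. It covers the methods of \cite{DRUID} once their messages are written with finitely many bits.

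\subsection{Background on pointer chasing}
Let $\Sigma$ be an alphabet of even size $N$ with a fixed element $p_0$. A \emph{path} is any sequence $p=(p_0,p_1,\dots,p_T)$ in $\Sigma$ that starts at this element. Let $\pi_1,\dots,\pi_T:\Sigma\to\Sigma$ be independent, uniformly random tables. Party 1 holds the tables with odd indices and party 2 those with even indices. We denote these index sets by $\mathcal T_1$ and $\mathcal T_2$. The paths that party $j$ considers possible are
\[
\mathcal P_j=\{p:\ p_t=\pi_t(p_{t-1})\text{ for all }t\in\mathcal T_j\}.
\]
The intersection $\mathcal P_1\cap\mathcal P_2$ consists of a single path $p^\star$. The following is a version of the theorem of Nisan and Wigderson \cite{NW}.

\begin{lemma}\label{pc}
Suppose that the parties simultaneously exchange $B$ bits in each round and that $N\ge100T^3B$. After $T-2$ rounds, neither party can output $p_T^\star$ with probability $2/3$.

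\textit{Proof}: See Appendix \ref{appA}.
\end{lemma}

\subsection{Introduction to convex interpolation}
We specify the objectives through their gradients at finitely many points, using a theorem of Taylor, Hendrickx, and Glineur \cite{THG}.

\begin{lemma}\label{interp}
Consider finitely many triples $(x,g,v)\in\R^d\times\R^d\times\R$ such that every ordered pair of them satisfies
\begin{equation}
v'-v-\ip{g}{x'-x}\ge\tfrac1{2L}\norm{g-g'}^2.\label{thg}
\end{equation}
Then some convex $L$-smooth function $\phi$ on $\R^d$ satisfies $\nabla\phi(x)=g$ for every triple.

\textit{Proof}: See Appendix \ref{appA}.
\end{lemma}

\section{Development of the hard instances}
Our plan is to assign a point $x(p)$ to every path and to let each party build a convex function from its own tables, so that the sum is minimized at $x(p^\star)$. The template is Nesterov's chain \cite{Nesterov}, with alternate links given to the two parties as in \cite{AS}. Here each position in the chain carries a unit vector that encodes a pointer.

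There are far more pointers than dimensions, so these vectors cannot be orthogonal. Our construction remains convex as long as the overlaps between two diverged paths add up to a small constant over $k$ steps. Making each overlap of order $1/k$ by the usual codes costs about $k^2$ coordinates per step, which yields only $k\approx d^{1/3}$. Instead, we allow much larger overlaps and make them rare. At each step a path occupies one of about $k$ mutually orthogonal cells, chosen according to its history. Diverged paths seldom occupy the same cell.

\subsection{Windows and labels}
Let $K$ be a power of two and let $c,h,k,S$ be positive integers with $k\le K^h$. Let $\F\subset\F'$ be the fields with $K$ and $K^2$ elements. We identify $\F$ with $\{0,\dots,K-1\}$ and set
\[
\Sigma=\F^c,\quad T=Sk-1,\quad C=c(h+1),\quad\gamma=C/K^2.
\]
The times $0,\dots,T$ are split into \emph{epochs} $J_s=\{sk,\dots,sk+k-1\}$, $0\le s<S$. For $t\in J_s$, let $\sigma_1(t),\dots,\sigma_h(t)$ be the base-$K$ digits of $t-sk$, starting with the most significant.

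A \emph{window} of depth $i\in\{0,\dots,h\}$ is a nonempty set consisting of all times in one epoch with prescribed first $i$ digits. Windows of different depths are regarded as distinct. The windows of an epoch form a tree with at most $K$ children per node, whose leaves are the single times. We write $\tau(I)$ for the first time in a window $I$ and $I^+$ for its parent.

Fix a path $p$. If $I$ has depth $i$ and ancestors $I_0,\dots,I_i=I$, its \emph{label} is
\[
\big(p_{\tau(I_0)},\dots,p_{\tau(I_i)}\big)\in\F^{c(i+1)}.
\]
We read the label as the coefficient list of a polynomial $P_I$ over $\F$ of degree less than $C$. The label of a time $t$ is that of the leaf $\{t\}$.

\subsection{The nested code}
Let $I_0,\dots,I_h=\{t\}$ be the windows containing $t$. The \emph{cell} and the \emph{codeword} of $p$ at time $t$ are
\begin{align*}
\chi_t&=\big(P_{I_0}(\sigma_1(t)),\dots,P_{I_{h-1}}(\sigma_h(t))\big)\in\F^h,\\
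U_t&=\{(\chi_t,\alpha,P_{I_h}(\alpha)):\alpha\in\F'\}\subset\Omega,
\end{align*}
where $\Omega=\F^h\times\F'\times\F'$. Since $|U_t|=K^2$, the vector $u_t=\one_{U_t}/K$ is a nonnegative unit vector of dimension $K^{h+4}$.

For two paths $p,p'$, let $D_t=1$ if their labels at time $t$ differ, and $D_t=0$ otherwise. Note that $D_0=0$. With this convention, we define the following linear form in $D=(D_1,\dots,D_T)$:
\begin{equation}
W_s(D)=D_{sk}+\sum_{I}\big(D_{\tau(I)}-D_{\tau(I^+)}\big),\label{Ws}
\end{equation}
where $I$ ranges over the windows of positive depth in $J_s$.

\begin{lemma}\label{code}
For any two paths $p,p'$, the following hold.
\begin{enumerate}
\item[(i)] If $p_t=\pi_t(p_{t-1})$ and $p'_t=\pi_t(p'_{t-1})$, then $D_t\le D_{t-1}$.
\item[(ii)] $\ip{u_t}{u'_t}=1-D_t+e_t$, where $0\le e_t\le\gamma$, and $e_t=0$ unless $D_t=1$ and $\chi_t=\chi_t'$.
\item[(iii)] $\sum_{t\in J_s}e_t\le\eta W_s(D)$, where $\eta=C^{h+1}/K^2$.
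\end{enumerate}
\textit{Proof}: See Appendix \ref{appB}.
\end{lemma}

\begin{remark}
Graphs of polynomials are a classical family of sets with small intersections \cite{KS}, and encodings that keep diverged histories apart go back to tree codes \cite{Schulman}. The property we need is (iii). Its constant grows like $C^h$, while the length of an epoch grows like $K^h$. Moreover, its right-hand side is \emph{linear} in $D$, so we can compensate for it by slightly changing the weights of the chain.
\end{remark}

\subsection{Local objectives}\label{objectives}
In this subsection we assume
\begin{equation}
K\ge60hC^{h+1},\qquad d\ge bkK^{h+4},\label{cond}
\end{equation}
where $b=\lceil\log(160k)\rceil$. Choose $bk$ disjoint blocks of $K^{h+4}$ coordinates in $\R^d$, and regard $u_t$ as a vector supported on block $t\bmod bk$. Reusing blocks in this way keeps the dimension independent of the number of epochs. Set $r_t=2^{-\lfloor t/k\rfloor}$, $\lambda=1/(20k)$, and $L=60k$. Define the linear forms and weights
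\begin{gather*}
E(D)=\sum_{t=1}^Tr_t^2D_t,\qquad W(D)=\sum_{s=0}^{S-1}4^{-s}W_s(D),\\
\omega_t=4\lambda E(\one_{\ge t})+2\eta W(\one_{\ge t}),\qquad 1\le t\le T.
\end{gather*}
For $j\in\{1,2\}$, the numbers $a_{j,t}$ are defined by the identity of linear forms
\begin{multline}
\sum_{t=1}^Ta_{j,t}r_t^2D_t=\sum_{t\in\mathcal T_j}\omega_t(D_{t-1}-D_t)\\
+\lambda E(D)+\eta W(D).\label{adef}
\end{multline}
They do not depend on the tables. To each path we attach the vectors
\begin{equation}
x(p)=\sum_{t=1}^Tr_tu_t,\qquad g_j(p)=\sum_{t=1}^Ta_{j,t}r_tu_t.\label{xg}
\end{equation}

\begin{lemma}\label{geom}
We have $\omega_t\ge0$ and $|a_{j,t}|\le1$. Every path $p$ satisfies
\begin{equation}
g_1(p)+g_2(p)+2\lambda x(p)=0\label{balance}
\end{equation}
and $\norm{x(p)},\norm{g_j(p)}\le\sqrt{2k}$. Distinct paths satisfy $\norm{x(p)-x(p')}\ge2^{1-S}$.

\textit{Proof}: See Appendix \ref{appB}.
\end{lemma}

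\begin{lemma}\label{convex}
For $j\in\{1,2\}$, there is a convex $L$-smooth function $\phi_j$, determined by the tables of party $j$, such that $\nabla\phi_j(x(p))=g_j(p)$ for all $p\in\mathcal P_j$.

\textit{Proof}: See Appendix \ref{appB}.
\end{lemma}

By (\ref{balance}) and Lemma \ref{convex}, the function $\phi_1+\phi_2+\lambda\norm{\cdot}^2$ has the unique minimizer $x(p^\star)$.

\section{Network description}
Following \cite{Scaman}, we place the two functions far apart. Let $\mathcal V_1,\mathcal V_2$ be disjoint sets of $\beta m\ge1$ agents each, and let $\Delta$ be their distance in $G$. With $\mu=2\beta\lambda$ and a scale $\rho>0$, define
\begin{equation}
f_i(x)=\frac12\norm x^2+
\begin{cases}
\phi_j(\rho x)/(\mu\rho^2),& i\in\mathcal V_j,\\
0,&\text{otherwise}.
\end{cases}\label{inst}
\end{equation}
At the point $x(p^\star)/\rho$, the gradient of $\sum_if_i$ equals
\[
\frac{\beta m}{\mu\rho}\big(g_1(p^\star)+g_2(p^\star)+2\lambda x(p^\star)\big)=0.
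\]
Hence $x^\star=x(p^\star)/\rho$. The next lemma charges about $\Delta/2$ rounds for each pointer. It uses a two-party simulation of the kind common in distributed computing \cite{DasSarma}.

\begin{lemma}\label{sim}
Let $N\ge100T^3m^3B$. If an $R$-round algorithm run on (\ref{inst}) lets its designated agent determine $p^\star_T$ with probability at least $2/3$, then $R>(T-2)\Delta/2$.

\textit{Proof}: See Appendix \ref{appA}.
\end{lemma}

\section{Analysis}
We first state the lower bound for smooth and strongly convex objectives. We then compare it with classical algorithms, and finally turn to linear programs.

\subsection{Lower bound}
\begin{theorem}\label{main}
Suppose that $G$ contains two disjoint sets of $\beta m\ge1$ agents at distance $\Delta$, and let $0<\varepsilon\le\min\{\kappa,md\}^{-5}$. Define
\begin{gather*}
\ell=\big\lceil\log\big(mdB\log\tfrac1\varepsilon\big)\big\rceil,\\
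H=\Big\lceil\sqrt{\log d/\log\ell}\,\Big\rceil,\qquad\Lambda=\ell^{6H+13}.
\end{gather*}
Under Assumptions \ref{asf} and \ref{asa},
\begin{equation}
R^\star\ge\frac{\Delta}{5}\left\lfloor\min\left\{\sqrt{\frac{\beta\kappa}{700}},\ \frac{\sqrt d}{\Lambda}\right\}\right\rfloor\log\frac1\varepsilon.\label{lb}
\end{equation}
\textit{Proof}: See Appendix \ref{appC}.
\end{theorem}

\begin{remark}\label{loss}
We have $\log\Lambda\le6\sqrt{\log d\log\ell}+19\log\ell$. Hence $\Lambda=d^{o(1)}$ whenever $m$, $B$, and $\log(1/\varepsilon)$ are at most $\exp(d^{o(1)})$. On every graph one may take $\beta=1/m$ and $\Delta=\operatorname{diam}(G)$. On paths, cycles, and square grids one may take $\beta$ constant and $\Delta$ proportional to the diameter.
\end{remark}

\begin{remark}
The theorem remains true for twice differentiable objectives with Lipschitz Hessians, as assumed in \cite{DRUID}, provided that the Lipschitz constant may depend on $\varepsilon$. Indeed, convolving each $f_i$ with a sufficiently narrow smooth density preserves strong convexity and smoothness. It changes $\nabla f_i(0)$ and $x^\star$ arbitrarily little, and the corresponding inequalities in the proof are strict.
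\end{remark}

\subsection{Matching upper bound}
The following bound is classical \cite{NN,Nesterov}. We only check that finite messages suffice.

\begin{lemma}\label{ub}
Let $\varepsilon\le1$ and $\Gamma=md\kappa/\varepsilon$. There is $B_0=\Theta((m+d)^2\log\Gamma)$ such that, for $B\ge B_0$,
\[
R^\star=\mathcal O\big(\operatorname{diam}(G)\min\{\sqrt\kappa,\sqrt{md}\}\log\Gamma\big).
\]
\textit{Proof}: See Appendix \ref{appC}.
\end{lemma}

\begin{corollary}\label{tight}
Fix $G$ and let $d\to\infty$. Suppose that $\kappa\ge700m$, $\varepsilon\le(md\kappa)^{-5}$, and $B_0\le B\le\exp(d^{o(1)})$. Then
\[
d^{-o(1)}\le\frac{R^\star}{\sqrt{\min\{\kappa,d\}}\,\log(1/\varepsilon)}\le\mathcal O(1).
\]
If also $\kappa\le d^{1-\delta}$ for a fixed $\delta>0$, then $R^\star=\Theta(\sqrt\kappa\log(1/\varepsilon))$.

\textit{Proof}: Combine Lemma \ref{ub} with Theorem \ref{main} for $\beta=1/m$. Remark \ref{loss} applies because $\log(1/\varepsilon)=\mathcal O(B)$. \QEDB
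\end{corollary}

Table \ref{table} summarizes the two regimes. In the first, neither local curvature nor transmitted curvature improves on acceleration by more than a constant factor. In the second, Hessians already achieve what much longer messages can, up to $d^{o(1)}$.

\begin{table}[t]
\caption{Rounds divided by $\log(1/\varepsilon)$, up to constants, in the setting of Corollary \ref{tight}.}
\centering
\begin{tabular}{lccl}
\hline\hline
Regime & Necessary & Sufficient & Method\\
\hline
$\kappa\le d^{1-\delta}$ & $\sqrt\kappa$ & $\sqrt\kappa$ & Accelerated gradient\\
$\kappa\ge d$ & $d^{1/2-o(1)}$ & $\sqrt d$ & Path following\\
\hline
\end{tabular}
\label{table}
\end{table}

\subsection{Linear programs}
The functions in Lemma \ref{convex} interpolate exponentially many points. The obstruction does not depend on this. The tree structure of the code allows it to be expressed by polynomially many linear inequalities.

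\begin{theorem}\label{lp}
For every $\delta>0$ and $a\ge1$ there is $a'$ such that the following holds for all large $d$. Consider systems of at most $d^{a'}$ linear inequalities in $d$ variables that have a solution in $\{0,1\}^d$, with data in $[-1,1]$ of $\mathcal O(\log d)$ bits each. The task is to find, with probability at least $2/3$, a point of $[0,1]^d$ that violates no inequality by more than $1/d$.
\begin{enumerate}
\item[(i)] If the inequalities are divided between two agents that exchange $d^a$ bits per round, then $d^{1/2-\delta}$ rounds are necessary.
\item[(ii)] If the inequalities are read as a stream by an algorithm with $d^a$ bits of memory, then $d^{1/2-\delta}$ passes are necessary.
\end{enumerate}
\textit{Proof}: See Appendix \ref{appD}.
\end{theorem}

\begin{remark}
Up to logarithmic factors, the streaming interior-point method of \cite{Liu} solves linear programs in $\sqrt d$ passes with $d^2$ memory. The exponent in Theorem \ref{lp} is therefore optimal for every $a>2$. In particular, it cannot be improved by any method whose iterations access the constraints through polynomially many sums or samples of polynomial precision, whatever barrier or order of derivatives is used.
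\end{remark}

\section{Conclusions}
On a fixed network, the round complexity of smooth and strongly convex optimization with large messages is $\sqrt{\min\{\kappa,d\}}\log(1/\varepsilon)$, up to a factor $d^{o(1)}$. The square root in the iteration count of interior-point methods is thus a requirement of communication, which persists when every agent can compute anything about its own data. The result is asymptotic and concerns the worst case, so it does not exclude gains from curvature on structured data. We have not determined whether the loss $\Lambda$ can be made polylogarithmic, and our two bounds are not matched in their dependence on $m$ when $\kappa\ge d$.

\appendices
\section{}\label{appA}
\textit{Proof of Lemma} \ref{pc}: By averaging, we may fix the randomness of the protocol. Let $\mathcal H_r$ consist of the messages of rounds $1,\dots,r$ and the tables $\pi_1,\dots,\pi_r$. Each item in this record is a function of the earlier items and one party's input. Hence the two inputs are independent given $\mathcal H_r$. Let $\xi_r$ be the expected total variation distance between the uniform law and the law of $p^\star_{r+1}$ given $\mathcal H_r$. Then $\xi_0=0$.

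Fix $1\le r<T$. Let $X$ be the input containing $\pi_r$, and $Y$ the input containing $\pi_{r+1}$. Let $\mathcal G$ consist of $\mathcal H_{r-1}$ and the message sent in round $r$ by the owner of $Y$. By conditional independence, the law of $X$ given $\mathcal G$ is its law given $\mathcal H_{r-1}$. Likewise, the law of $Y$ given $\mathcal H_r$ is its law given $\mathcal G$.

For $q\in\Sigma$, let $\varphi(\mathcal G,q)\in[0,1]$ be the total variation distance from uniform of the law of $\pi_{r+1}(q)$ given $\mathcal G$. Since $p_r^\star$ is a function of $X$ and $\mathcal H_{r-1}$, and is determined by $\mathcal H_r$,
\[
\xi_r=\mathbb E\,\varphi(\mathcal G,p^\star_r)\le\xi_{r-1}+\frac1N\sum_{q\in\Sigma}\mathbb E\,\varphi(\mathcal G,q).
\]
The entries of $\pi_{r+1}$ are independent. By the inequalities of Pinsker and Jensen, the last average is therefore at most $\sqrt{\mathrm I(\pi_{r+1};\mathcal G)/(2N)}$, where $\mathrm I$ is mutual information in nats. This information is at most $2rB$, because $\pi_{r+1}$ is independent of the earlier tables. Thus $\xi_{T-1}\le T\sqrt{TB/N}\le1/10$.

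Suppose that a party guesses $p_T^\star$ with probability $2/3$ after $T-2$ rounds. Split $\Sigma$ into two equal halves, and let this party announce in round $T-1$ which half contains its guess. The announcement is determined by $\mathcal H_{T-1}$, so it is correct with probability at most $1/2+\xi_{T-1}<2/3$. This is a contradiction. \QEDB

\textit{Proof of Lemma} \ref{interp}: Let $\psi(y)$ be the maximum, over all triples, of $\ip xy-v+\norm{y-g}^2/(2L)$. This function is $(1/L)$-strongly convex, so its conjugate $\phi$ is convex and $L$-smooth. By (\ref{thg}), the maximum at $y=g$ is attained by the triple $(x,g,v)$. Hence $x\in\partial\psi(g)$, which is equivalent to $\nabla\phi(x)=g$. \QEDB

\textit{Proof of Lemma} \ref{sim}: Party 1 knows all objectives outside $\mathcal V_2$, and party 2 knows all objectives outside $\mathcal V_1$. Put $n=\lceil\Delta/2\rceil$. Assign an agent to party 1 if its distance from $\mathcal V_2$ is at least $n$. Every other agent is at distance at least $\Delta-n+1\ge n$ from $\mathcal V_1$ and is assigned to party 2.

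Suppose that both parties know all messages sent in the network so far. Given this history and the shared randomness, the messages that an agent sends in the next $n$ rounds depend only on the objectives within distance $n-1$ of it. Each party can therefore compute these messages for its own agents. One simultaneous exchange of at most $m^2nB\le m^3B$ bits extends the common history by $n$ rounds.

If $R\le(T-2)n$, the whole execution is simulated in $T-2$ exchanges. At least one party knows the objective of the designated agent and can compute its output. This contradicts Lemma~\ref{pc}. \QEDB

\section{}\label{appB}
\textit{Proof of Lemma} \ref{code}: (i) Suppose $D_{t-1}=0$. The label at time $t-1$ contains $p_{t-1}$, so $p_t=p'_t$. Each window containing $t$ either starts at $t$ or also contains $t-1$. All entries of the two labels at time $t$ therefore agree.

(ii) Equal labels give equal codewords, and different cells give disjoint codewords. If the labels differ, the two leaf polynomials are distinct and agree at fewer than $C$ points of $\F'$. In that case $|U_t\cap U_t'|\le C$.

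(iii) The label of the time $\tau(I)$ is the label of $I$ with its last pointer repeated. Hence $D_{\tau(I)}=1$ exactly when the two labels of $I$ differ. If they differ, so do the labels of all descendants of $I$. Call $I$ \emph{initial} if its labels differ and it either has depth $0$ or has a parent whose labels agree. By (\ref{Ws}), $W_s(D)$ is the number of initial windows in $J_s$. Every time with $D_t=1$ lies in an initial window.

Fix an initial window $I$ of depth $i$, and consider a time $t\in I$ with $\chi_t=\chi_t'$. For $i\le n<h$, the digit $\sigma_{n+1}(t)$ is a root of the nonzero polynomial $P_{I_n}-P'_{I_n}$, where the window $I_n$ is determined by the preceding digits. Each successive digit thus has at most $C$ possible values, and $I$ contains at most $C^h$ such times. By (ii), each contributes at most $\gamma$, and $\gamma C^h=\eta$. \QEDB

In the next two proofs we put $\theta=2^{-b}\le1/(160k)$. We write $t\prec t'$ if $t<t'$ and the two times use the same block. Vectors in different blocks are orthogonal, and $r_{t+bk}=\theta r_t$. Consequently,
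\begin{equation}
\sum_{t':\,t\prec t'}r_{t'}\le2\theta r_t.\label{tail}
\end{equation}

\textit{Proof of Lemma} \ref{geom}: Let $t\ge1$ lie in $J_s$. The value $W_{s'}(\one_{\ge t})$ is $0$ for $s'<s$ and $1$ for $s'>s$. For $s'=s$ and $t=sk$, it equals $1$. For $s'=s$ and $t>sk$, it counts the windows $I$ with $\tau(I^+)<t\le\tau(I)$. The parent of such a window contains $t$, so there are at most $hK$ of them. Using (\ref{cond}), we obtain
\[
0\le\eta W(\one_{\ge t})\le\eta\big(hK+\tfrac13\big)r_t^2\le r_t^2/30.
\]
Also $0\le E(\one_{\ge t})\le\frac43kr_t^2$. Hence $0\le\omega_t\le r_t^2/3$.

The coefficient of $D_t$ in $W$ is $W(\one_{\ge t})-W(\one_{\ge t+1})$, where $\one_{\ge T+1}=0$. Reading off the coefficient of $D_t$ in (\ref{adef}) gives $|a_{j,t}|\le\frac13+\frac13+\frac1{20}+\frac1{30}<1$.

Since $D=\sum_t(D_t-D_{t-1})\one_{\ge t}$, linearity yields
\[
\sum_{t=1}^T\omega_t(D_t-D_{t-1})=4\lambda E(D)+2\eta W(D).
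\]
Adding (\ref{adef}) for $j=1,2$ therefore gives the form $-2\lambda E(D)$. Thus $a_{1,t}+a_{2,t}=-2\lambda$ for every $t$, which proves (\ref{balance}).

By (\ref{tail}), both $\norm{x(p)}^2$ and $\norm{g_j(p)}^2$ are at most $(1+4\theta)\sum_tr_t^2\le2k$. Finally, let $t$ be the first time with $p_t\ne p_t'$. The codewords agree before $t$, and $\norm{u_t-u_t'}^2\ge2-2\gamma$ with $\gamma\le1/60$. Restricting to the block of $t$ gives
\[
\norm{x(p)-x(p')}\ge r_t\big(\sqrt{2-2\gamma}-2\sqrt2\,\theta\big)\ge r_t\ge2^{1-S}.
\]
This proves the last claim. \QEDB

\textit{Proof of Lemma} \ref{convex}: Fix $j$ and abbreviate $a_t=a_{j,t}$. We assign to each path the value
\[
v(p)=\sum_{1\le t<t'\le T}a_tr_tr_{t'}\ip{u_t}{u_{t'}},
\]
and verify (\ref{thg}) for the triples $(x(p),g_j(p),v(p))$, $p\in\mathcal P_j$. Fix $p,p'\in\mathcal P_j$ and denote the left-hand side of (\ref{thg}) by $Q$. Expanding with (\ref{xg}) gives
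\begin{align*}
Q={}&\sum_ta_tr_t^2\ip{u_t}{u_t-u_t'}\\
&+\sum_{t\prec t'}a_tr_tr_{t'}\ip{u_t'-u_t}{u'_{t'}}\\
&+\sum_{t\prec t'}a_{t'}r_tr_{t'}\ip{u_{t'}}{u_t-u'_t}.
\end{align*}
All the vectors $u_t,u_t'$ are nonnegative unit vectors, so each inner product in the last two sums has absolute value at most $D_t$. By (\ref{tail}), these sums total at least $-4\theta E(D)$.

By Lemma \ref{code}(ii), the first sum equals $\sum_ta_tr_t^2(D_t-e_t)$. Lemma \ref{code}(i), the inequality $\omega_t\ge0$, and (\ref{adef}) imply
\[
\sum_ta_tr_t^2D_t\ge\lambda E(D)+\eta W(D).
\]
Lemma \ref{code}(iii) and $|a_t|\le1$ imply $\sum_ta_tr_t^2e_t\le\eta W(D)$. Therefore
\[
Q\ge(\lambda-4\theta)E(D)\ge\frac{E(D)}{40k}.
\]
On the other hand, $\norm{u_t-u_t'}\le\sqrt2D_t$ and (\ref{tail}) give
\[
\frac{\norm{g_j(p)-g_j(p')}^2}{2L}\le\frac{(2+8\theta)E(D)}{120k}\le\frac{E(D)}{40k}.
\]
Thus (\ref{thg}) holds, and Lemma \ref{interp} provides $\phi_j$. The triples depend only on $\mathcal P_j$. \QEDB

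\section{}\label{appC}
\textit{Proof of Theorem} \ref{main}: Let $k$ be the integer part appearing in (\ref{lb}). We may assume $k\ge1$. Then $d\ge\Lambda^2$, so $\ell\ge\log d\ge38$. Since $H\le\sqrt\ell+1$, we have $H+1\le\ell$ and $60H\le\ell^2$.

\textit{Parameters.} Let $K$ be the power of two in $[\ell^{2H+4},2\ell^{2H+4})$, and let $h$ be the least positive integer with $K^h\ge k$. As $K^H\ge\ell^{H^2}\ge d$, we have $h\le H$. Also $K^h\le Kk$ and $K^3\le\Lambda$. Set
\[
c=\ell,\quad S=\big\lfloor\tfrac12\log\tfrac1\varepsilon\big\rfloor,\quad\nu=\min\{\kappa,md\},\quad\rho=\nu^2.
\]
Then $C\le\ell^2$ and $60hC^{h+1}\le\ell^{2H+4}\le K$. Moreover, $b\le\ell+9\le K$, so
\[
bkK^{h+4}\le K^6k^2\le\Lambda^2k^2\le d.
\]
This verifies (\ref{cond}). Since $T\le d\log(1/\varepsilon)$, we also have
\[
N=K^\ell\ge100\cdot2^{3\ell}\ge100T^3m^3B.
\]

\textit{Admissibility.} The choice of $k$, together with $m\ge1/\beta$ and $\Lambda^2\ge700$, gives $\nu\ge700k^2/\beta$. The functions (\ref{inst}) are $1$-strongly convex, and their smoothness constant is at most
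\[
1+L/\mu=1+600k^2/\beta\le\kappa.
\]
By Lemmas \ref{geom} and \ref{convex}, $\norm{\nabla\phi_j(0)}\le(1+L)\sqrt{2k}$. Hence $\norm{\nabla f_i(0)}\le900k^{5/2}/(\beta\rho)<1$, and Assumption \ref{asf} holds.

\textit{Decoding.} If $\norm{\hat x-x^\star}\le\varepsilon$, then
\[
\norm{\rho\hat x-x(p^\star)}\le\nu^2\varepsilon\le\varepsilon^{3/5}<2^{-S}.
\]
By Lemma \ref{geom}, $p^\star$ is then the unique path whose point is nearest to $\rho\hat x$. The map $p\mapsto x(p)$ does not depend on the tables, so the designated agent recovers $p_T^\star$. Lemma \ref{sim} yields
\[
R^\star>\frac\Delta2(Sk-3)\ge\frac{\Delta k}2(S-3).
\]
Finally, $\log(1/\varepsilon)\ge5\log700>40$, which implies $S-3\ge\frac25\log(1/\varepsilon)$. This proves (\ref{lb}). \QEDB

\textit{Proof of Lemma} \ref{ub}: Summing local quantities along a breadth-first tree and broadcasting the next iterate takes $2\operatorname{diam}(G)$ rounds. It suffices to count iterations and bits.

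Suppose $\kappa\le md$. Accelerated gradient descent on $\frac1m\sum_if_i$ needs $n=\mathcal O(\sqrt\kappa\log\Gamma)$ iterations \cite[Sec.~2.2]{Nesterov}. Each iteration is an $\mathcal O(1)$-Lipschitz map of the state. Rounding to $\mathcal O(n+\log\Gamma)$ bits per coordinate therefore changes the output by at most $\varepsilon/2$, and such vectors fit in $B_0$ bits.

Suppose $\kappa>md$. Normalize $f_i(0)=0$, so that $|f_i(x)|\le4\kappa$ for $\norm x\le2$. Every bounded open convex set in $\R^{d+1}$ has a self-concordant barrier with parameter $\mathcal O(d)$ \cite{NN}. Agent $i$ takes such a barrier for
\[
\{(x,y_i):\norm x<2,\ f_i(x)<y_i<6\kappa\}.
\]
The sum $\Psi$ of these barriers has parameter $\vartheta=\mathcal O(md)$ in the variable $z=(x,y_1,\dots,y_m)$. Its domain has diameter $\Gamma^{\mathcal O(1)}$ and contains the open unit ball around $z^0=(0,5\kappa,\dots,5\kappa)$. By strong convexity, it suffices to minimize $\ip{w_0}z:=\sum_iy_i$ within $\varepsilon^2/2$.

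We use two-stage path following \cite[Sec.~5.3]{Nesterov}. Let $\norm\cdot_z$ be the norm given by $\nabla^2\Psi(z)$ and $\norm\cdot_z^*$ its dual. If $\norm{\nabla\Psi(z)+w}^*_z\le1/4$, one exact Newton step for $\Psi+\ip w\cdot$ reduces this quantity to at most $1/9$. Once it is at most $1/8$, multiplying $w$ by $1\pm1/(10\sqrt\vartheta)$ keeps it below $1/4$. Start from $z^0$ and $w=-\nabla\Psi(z^0)$, and shrink $w$ to norm $\Gamma^{-\mathcal O(1)}$. Replace it by an equally small vector $sw_0$, and increase $s$ until the gap bound $2\vartheta/s$ is below $\varepsilon^2/2$. This takes $\mathcal O(\sqrt\vartheta\log\Gamma)$ steps, with $\norm w\le\Gamma^{\mathcal O(1)}$ throughout.

It remains to bound the precision. If $\norm{z'-z^0}\le1/2$, then $\norm{\nabla\Psi(z')}\le2\vartheta$. For an iterate $z$ and $r=\norm{z'-z}_z$, self-concordance gives
\[
\frac{r^2}{1+r}\le\ip{\nabla\Psi(z')-\nabla\Psi(z)}{z'-z}\le\Gamma^{\mathcal O(1)}+\frac r4.
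\]
So $r\le\Gamma^{\mathcal O(1)}$ for all such $z'$, which bounds $\nabla^2\Psi(z)$ from above by $\Gamma^{\mathcal O(1)}$. The unit ball of $\norm\cdot_z$ around $z$ lies in the domain, which bounds it from below by $\Gamma^{-\mathcal O(1)}$. Rounding iterates, gradients, and Hessians to $\mathcal O(\log\Gamma)$ bits per entry is therefore absorbed by the margin between $1/9$ and $1/8$. \QEDB

\section{}\label{appD}
\textit{Proof of Theorem} \ref{lp}: Fix $h\ge1$ with $h/(2h+4)>1/2-\delta$. Let $K$ be the largest power of two with $K^{2h+4}\le d$. We use one epoch of length $k=K^h$, so $T=k-1$, and we set $c=\lceil a(2h+5)\rceil+3h+1$. The number $C$ does not depend on $d$. For large $d$ we have $d\le K^{2h+5}$ and
\begin{gather*}
N\ge100k^3d^a,\qquad K\ge2(2C)^{h+1},\\
(k-2)/2\ge d^{1/2-\delta}.
\end{gather*}

\textit{The system.} The variables are $y_{t,o}\in[0,1]$ for $0\le t\le T$ and $o\in\Omega$. There are $K^{2h+4}\le d$ of them, and the remaining coordinates are unused. Write $y_t(U)=K^{-2}\sum_{o\in U}y_{t,o}$.

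For a path $p$, let $z_t^p=y_t(U_t)$. For a window $I$ of depth $i$, let $M_I^p=y_{\tau(I)}(\Omega_I)$. Here $\Omega_I$ consists of the points of $\Omega$ whose first $i$ symbols agree with those of $\chi_{\tau(I)}$. These symbols of $\chi_t$ are the same for all $t\in I$. Since $U_{\tau(I)}\subset\Omega_I$, we have $M^p_I\ge z^p_{\tau(I)}$.

For every path $p$, every time $t$, and every window $I$ of depth less than $h$, we impose
\begin{gather}
z^p_0\ge1,\qquad y_t(\Omega)\le1,\label{L1}\\
\sum_{I'\text{ child of }I}\big(M^p_{I'}-z^p_{\tau(I)}\big)\le2C\big(M_I^p-z^p_{\tau(I)}\big).\label{L2}
\end{gather}
These inequalities do not involve the tables and are given to agent 1. For every $t\ge1$ and every path with $p_t=\pi_t(p_{t-1})$, the owner of $\pi_t$ receives
\begin{equation}
z^p_{t-1}-z^p_t\le2\gamma\big(M^p_{\{t-1\}}-z^p_{t-1}\big).\label{L3}
\end{equation}
Inequality (\ref{L2}) depends on $p$ only through the label of $I$, and (\ref{L3}) only through the label of $t-1$. Thus there are $\mathcal O(hkK^C)\le d^{a'}$ distinct inequalities. All data are integer multiples of $K^{-4}$ in $[-1,1]$.

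\textit{Feasibility.} Let $y_{t,\cdot}$ be the indicator of the codeword of $p^\star$ at time $t$. Then (\ref{L1}) holds, and every $M_I^p$ is $0$ or $1$. Consider (\ref{L2}). If $p$ and $p^\star$ give $I$ the same label, or if $M_I^p=0$, both sides vanish. Otherwise $z^p_{\tau(I)}\le\gamma\le1/2$, so the right-hand side is at least $C$. The two polynomials of $I$ are then distinct. Hence at most $C$ children have $M^p_{I'}=1$, and the left-hand side is at most $C$.

Consider (\ref{L3}). If the labels at time $t-1$ agree, both sides vanish by Lemma \ref{code}(i). If the cells at time $t-1$ differ, then $M^p_{\{t-1\}}=z_{t-1}^p=0$ and the inequality holds. In the remaining case, the left-hand side is at most $\gamma$ and the right-hand side is at least $2\gamma(1-\gamma)\ge\gamma$.

\textit{Decoding.} Let $y\in[0,1]^d$ violate each inequality by at most $\zeta=1/d$. Take $p=p^\star$, drop the superscript, and define
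\begin{gather*}
\Phi_i=\sum_{I\text{ of depth }i}\big(M_I-z_{\tau(I)}\big),\\
Z=\sum_{t=1}^T\max\{z_{t-1}-z_t,0\}.
\end{gather*}
By (\ref{L1}), $\Phi_0\le2\zeta$. For a child $I'$ of $I$, the difference $z_{\tau(I)}-z_{\tau(I')}$ is at most the part of $Z$ contributed by the times in $I$. Summing (\ref{L2}) over the windows of depth $i$ therefore gives
\[
\Phi_{i+1}\le2C\Phi_i+KZ+k\zeta.
\]
It follows that $\Phi_h\le(2C)^h(KZ+(k+2)\zeta)$. The right-hand side of (\ref{L3}) is nonnegative, and $2\gamma(2C)^h\le1/(2K)$. Summing (\ref{L3}) thus yields
\[
Z\le2\gamma\Phi_h+k\zeta\le Z/2+2k\zeta.
\]
Hence $Z\le4k\zeta$, and $z_T\ge1-(4k+1)\zeta\ge0.9$ for large $d$.

The codeword of any other label at time $T$ meets the true codeword in at most $C$ points. By (\ref{L1}), its mass is at most $1+\zeta-0.9+\gamma<1/2$. So $y$ determines the label of $p^\star$ at time $T$, and with it $p_T^\star$, without reference to the tables.

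By Lemma \ref{pc}, at least $T-1=k-2$ rounds are needed, which proves (i). Two agents can simulate a pass of a streaming algorithm in two rounds by handing over its memory. At least $(k-2)/2$ passes are therefore needed, which proves (ii). \QEDB

\end{document}
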